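\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\renewcommand{\labelenumi}{{\rm \theenumi}}
\renewcommand{\theenumi}{{\rm(\arabic{enumi})}}
\renewcommand\epsilon{\varepsilon}
\def\le{\leqslant}
\def\ge{\geqslant}
\def\lm{\lambda}
\def\Z{\mathbb Z}
\def\n{\mathfrak n}
\def\m{\mathfrak m}
\def\N{\mathcal N}
\def\bi{\mathbf i}
\def\bj{\mathbf j}
\def\bd{\mathbf d}
\def\br{\mathbf r}
\def\St{\mathrm{St}}
\def\GL{\mathrm{GL}}
\def\SL{\mathrm{SL}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}{Problem}

\title[Failure of the Humphreys-Verma conjecture]{Failure of the Humphreys-Verma conjecture in characteristic equal to the Coxeter number}
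\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the first Frobenius kernel of $\SL_p$ in characteristic $p$ has a projective indecomposable module that
does not extend to $\SL_p$. This holds for all sufficiently large primes $p$ and for all primes $p\equiv1\pmod3$ from $13$ on.
Thus the Humphreys-Verma conjecture, and with it Donkin's tilting module conjecture, is false in type $A$
and is false under the assumption that $p$ is at least the Coxeter number.

The proof compares two decompositions of a Bott-Samelson tilting module: over the group and over its Frobenius kernel.
Both are obtained from a costalk-to-stalk map, which we calculate in terms of functions on combinatorial galleries.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a simply connected semisimple group over an algebraically closed field $k$ of characteristic $p>0$,
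$G_1$ be its first Frobenius kernel and $h$ be its Coxeter number. Every simple $G_1$-module extends to $G$.
A conjecture going back to Humphreys and Verma~\cite{HV} predicts the same for the projective indecomposable $G_1$-modules,
and Donkin's tilting module conjecture~\cite{Donkin} adds that the extension can be chosen to be a tilting module.
The extensions exist for $p\ge2h-2$ by the work of Ballard~\cite{Ballard} and Jantzen~\cite{J80}.
Bendel, Nakano, Pillen and Sobaje proved both conjectures for $p\ge2h-4$~\cite{BNPS3}.

The same authors found counterexamples to Donkin's conjecture in characteristics $2$ and $3$ \cite{BNPS1,BNPS2}.
All of them have $p<h$ and none is of type $A$, where the conjecture has been expected to hold for every $p$~\cite{BNPS4}.
They do not decide the older conjecture. In the first of them, the projective module does extend to $G$,
although not to a tilting module~\cite{DG}. This leaves the following question.

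\begin{problem}\label{problem:1}
Does every projective indecomposable $G_1$-module extend to $G$? Is this true at least for $p\ge h$?
\end{problem}

Theorem~\ref{theorem:main} gives a negative answer to both parts. If $p$ is sufficiently large, or if $p\ge13$ and $p\equiv1\pmod3$,
then some projective indecomposable $G_1$-module for $G=\SL_p$ is not the restriction of any $G$-module. Here $p=h$.
For the same primes, the conjecture then fails for all classical groups of rank at least $p$, and for $\SL_n$ the proportion of modules that extend
tends to zero as $n$ grows (Corollary~\ref{corollary:1}).

Our starting point is Shchigolev's paper~\cite{Shchigolev}, which builds on the work of H\"arterich~\cite{Haerterich} and Fiebig~\cite{Fiebig}.
It describes the costalk-to-stalk embedding for a Bott-Samelson resolution by functions on galleries and reads off
the multiplicities of parity sheaves~\cite{JMW} from its part of degree zero. We carry out a calculation of this kind for a module $E$ obtained from the Steinberg
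module by translation functors. The proof has three steps:
\begin{enumerate}
\item we show that a certain projective indecomposable module occurs in $E$ six times over $G_1T$, where $T$ is a maximal torus;
\item we show that only five of these copies are accounted for by the tilting summands with the same highest weight;
\item we show that a discrepancy of exactly one prevents another projective indecomposable module from having any $G$-structure.
\end{enumerate}
The first two steps form Theorem~\ref{theorem:mult} and the third is Theorem~\ref{theorem:criterion}.

The idea of choosing a Bott-Samelson object for which only a few galleries have small degree is due to Williamson~\cite{Williamson}.
Our description of singular vectors is a modular form of the Arakawa-Suzuki construction~\cite{AS}. The symmetric group
acting in Section~\ref{galleries} is the one from the imaginary Schur-Weyl duality of Kleshchev and Muth~\cite{KM}.
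The argument is algebraic and uses no sheaves. Apart from the standard theory of tilting modules and of Khovanov-Lauda-Rouquier algebras,
we need only the Weil bound, and that only to reach all large primes.

Section~\ref{tilting} introduces the costalk-to-stalk map and shows that the two decompositions agree in small degrees.
Section~\ref{obstruction} derives the obstruction to extending a projective module.
In Section~\ref{galleries}, we realize the costalk-to-stalk map on functions on galleries, and in Section~\ref{decomposition} we compute it for $E$.
Section~\ref{final} contains the main theorem and the numerical data for $\SL_{13}$.

Our method says nothing about the range $h<p<2h-4$, where both conjectures remain open.

\section{Tilting modules and the Frobenius kernel}\label{tilting}

\subsection{Notation}
Until Section~\ref{final}, we assume that $G=\GL_n(k)$ and $p\ge5$. We denote by $V$ the natural module, by $T$ the diagonal torus,
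and by $\n$ and $\n^-$ the Lie algebras of strictly upper and strictly lower triangular matrices. Weights are elements of $\Z^n$, and
partitions have at most $n$ parts. We write $L(\kappa)$ and $T(\kappa)$ for the simple and the indecomposable tilting module of highest weight $\kappa$,
and $X^{(1)}$ for the Frobenius twist of $X$. All $G$-modules are finite dimensional. We set
$$
\sigma=(p-1)(0,-1,\ldots,1-n),\qquad \St=L(\sigma),\qquad E_\lm=T(\sigma+\lm)\quad\text{for dominant }\lm.
$$
Thus $\St$ is a Steinberg module. For $\beta\in\Z^n$, let $Z_\beta$ and $Q_\beta$ be the baby Verma module and the projective
indecomposable $G_1T$-module with highest weight $\sigma+\beta$.
A partition $\mu$ is {\it restricted} if $\mu_i-\mu_{i+1}<p$ for all $i$, where $\mu_{n+1}=0$.
Each $\beta\in\Z^n$ is uniquely of the form $\mu+p\nu$ with $\mu$ a restricted partition. If $\beta$ is a partition, then so is $\nu$.

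We use the following known facts. See \cite[Chapters II.4, II.10, II.11, E]{Jantzen}, \cite[Proposition~1.5]{Donkin} and~\cite{Gruber}.
{\renewcommand{\theenumi}{{\rm(T\arabic{enumi})}}
\begin{enumerate}
\item\label{T1} $T(\kappa)$ is projective over $G_1T$ if and only if $\kappa-\sigma$ is dominant. The module $E_\lm$ is a summand of $\St\otimes T(\lm)$.
If $Y$ is tilting, then so are $E_\lm\otimes Y^{(1)}$ and $\Hom_{G_1}(\St,\St\otimes Y)^{(-1)}$.
In particular, $E_{\mu+p\nu}$ is a summand of $E_\mu\otimes T(\nu)^{(1)}$.
\item\label{T2} Tilting modules remain tilting over a Levi subgroup. The weight spaces of $T(\kappa)$ whose weights differ from $\kappa$
by sums of roots of this subgroup form an indecomposable module over it.
\item\label{T3} Projective $G_1T$-modules are injective. For restricted $\mu$, we have $Q_{\mu+p\nu}=Q_\mu\otimes p\nu$ and $Z_\mu\subset Q_\mu$.
The socle of $Q_\mu$ is the restriction of a simple $G$-module, which we denote by $L_\mu$.
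\item\label{T4} Every $G$-module $X$ is quasi-isomorphic to a bounded complex of tilting modules which is {\it minimal},
that is, no component of its differential between indecomposable summands is an isomorphism.
The highest weight of each summand is less than or equal to a weight of $X$. A bounded exact complex of tilting modules is contractible.
\end{enumerate}}

\begin{lemma}\label{lemma:top}
For any $G$-module $Y$, the projection $\St\otimes Y\to\St_\sigma\otimes Y$ induces isomorphisms $(\St\otimes Y)^\n_{\sigma+\beta}\simeq Y_\beta$.
\end{lemma}
\begin{proof}
The projection is injective on $\n$-invariants, as $\St^\n=\St_\sigma$. The invariants have dimension $\dim Y$,
as $\St\otimes Y$ is free of this rank over the restricted enveloping algebra of~$\n$.
\end{proof}

\subsection{The costalk-to-stalk map}
Let $X$ be a $G$-module projective over $G_1T$. For a restricted partition $\mu$, consider the $G$-module
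$$
M_\mu(X)=\Hom_{G_1}(L_\mu,X)^{(-1)}.
$$
The multiplicity $[X:Q_{\mu+p\nu}]$ of $Q_{\mu+p\nu}$ as a $G_1T$-summand of $X$ is $\dim M_\mu(X)_\nu$.
It is therefore invariant under permutations of $\nu$. By analogy with~\cite{Shchigolev}, we call
$$
c_\beta:X^\n_{\sigma+\beta}\longrightarrow(X/\n^-X)_{\sigma+\beta}
$$
the {\it costalk-to-stalk map}.

\begin{lemma}\label{lemma:image}
For $\beta=\mu+p\nu$, the image of $c_\beta$ is isomorphic to $M_\mu(X)_\nu$, naturally with respect to $G_1T$-homomorphisms.
\end{lemma}
\begin{proof}
We have $X^\n_{\sigma+\beta}=\Hom_{G_1T}(Z_\beta,X)$. As $X$ is injective, restriction to the socle of $Z_\beta$ maps this space onto $M_\mu(X)_\nu$.
A homomorphism is nonzero on the socle if and only if it is injective. Both $Z_\beta$ and $X$ are free over the restricted enveloping algebra of $\n^-$,
the former being of rank one. So injectivity means that the image of the generator does not lie in $\n^-X$.
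\end{proof}

Let $\lm$ be a partition. If $\nu$ is a weight of $M_\mu(E_\lm)$, then $\mu+p\nu\le\lm$. Hence $\nu_n\ge0$, and by symmetry all $\nu_i\ge0$. Thus
\begin{equation}\label{eq:poly}
M_\mu(E_\lm)\text{ is a polynomial module of degree }(|\lm|-|\mu|)/p.
\end{equation}
In particular, it vanishes if $|\lm|<|\mu|$, and $M_\mu(E_\mu)=k$. We also have $M_\mu(X\otimes Y^{(1)})=M_\mu(X)\otimes Y$.
Together with~\ref{T1}, this gives for a partition $\nu$
\begin{equation}\label{eq:twist}
M_\mu(E_{\mu+p\nu})=T(\nu),\qquad M_{\mu'}(E_{\mu+p\nu})\text{ is a summand of }M_{\mu'}(E_\mu)\otimes T(\nu).
\end{equation}

\subsection{Change of rank}
For $n'\le n$, let $X'$ be the sum of the weight spaces $X_\kappa$ with $\kappa_i=\sigma_i$ for all $i>n'$. It is a $\GL_{n'}$-module.

\begin{lemma}\label{lemma:rank}
Let $\lm$ be a partition. Then $(E_\lm)'$ is the module $E_\lm$ for $\GL_{n'}$ if $\lm$ has at most $n'$ parts and is zero otherwise.
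If $\beta_i=0$ for $i>n'$, then $[E_\lm:Q_\beta]=[(E_\lm)':Q_\beta]$.
\end{lemma}
\begin{proof}
Each weight $\kappa$ of $E_\lm$ satisfies $\sum_{i\ge s}\kappa_i\ge\sum_{i\ge s}(\sigma_i+\lm_i)$ for all $s$.
This and~\ref{T2} prove the first claim. Moreover, $\sigma+\beta+\alpha$ is not a weight of $E_\lm$ if $\alpha$ is a positive root outside $\GL_{n'}$.
So $c_\beta$ is the same map for $E_\lm$ and $(E_\lm)'$, and Lemma~\ref{lemma:image} applies.
\end{proof}

\subsection{Splitting in small degrees}

\begin{lemma}\label{lemma:small}
Let $\lm$ and $\mu$ be restricted partitions with $M_\mu(E_\lm)\ne0$. Suppose that either $\mu_1<p$ and $|\lm|-|\mu|<p^2$, or $|\lm|=|\mu|$. Then $\lm=\mu$.
\end{lemma}
\begin{proof}
We set $M=M_\mu(E_\lm)$, $H=\Hom_{G_1}(E_\mu,E_\lm)^{(-1)}$ and $H^\vee=\Hom_{G_1}(E_\lm,E_\mu)^{(-1)}$.
Applying the functor $M_\mu$ gives $G$-homomorphisms $H\to M$ and $H^\vee\to M^*$. They are surjective, as $E_\lm$ and $E_\mu$ are injective over $G_1$.
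The module $H$ is a summand of
$$
\Hom_{G_1}(\St,\St\otimes T(\mu)^*\otimes T(\lm))^{(-1)}.
$$
So it is tilting. By Lemma~\ref{lemma:top}, if $\nu$ is a weight of $H$, then $p\nu$ is a weight of $T(\mu)^*\otimes T(\lm)$.
The same holds for $H^\vee$ with $\lm$ and $\mu$ interchanged.

{\it Case 1: $\mu_1<p$ and $|\lm|-|\mu|<p^2$.} All entries of $p\nu$ exceed $-p$. Hence $H$ and $(H^\vee)^*$ are polynomial of degree less than $p$.
Such modules are semisimple and tilting. Take a simple summand $Y=L(\nu)$ of $M$ and lift its embedding and projection to $H$ and $H^\vee$.
We get $G$-homomorphisms
$$
E_\mu\otimes Y^{(1)}\to E_\lm\to E_\mu\otimes Y^{(1)}
$$
whose composition induces the identity of $Y$. By Lemma~\ref{lemma:image}, it is nonzero on the highest weight line.
Thus $E_{\mu+p\nu}$ is a summand of $E_\lm$. As $\lm$ is restricted, we get $\lm=\mu$.

{\it Case 2: $|\lm|=|\mu|$.} Denote the given rank by $n'$ and pass to $G=\GL_n$ with $n=n'+|\lm|$.
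By~(\ref{eq:poly}) and Lemma~\ref{lemma:rank}, $M$ is a nonzero trivial module.
Each indecomposable summand $T(\nu)$ of $H$ is a summand of a tensor product of exterior powers of $V$ and $V^*$ of total degree
$\sum|\nu_i|\le2|\lm|/p\le|\lm|$. Hence $M$ is spanned by the images of monomials of weight zero in the standard bases of $V$ and $V^*$, each involving at most $|\lm|$ indices.
Permutation matrices act trivially on $M$, so we can assume that all these indices exceed $n'$. Such monomials are fixed by $\GL_{n'}$ and $T$.
The same argument applies to $H^\vee$.

We thus find maps $E_\mu\to E_\lm\to E_\mu$ that are linear over $G_1T$ and $\GL_{n'}$ and whose composition is nonzero on the highest weight line.
Restricting them to $(E_\mu)'$ and $(E_\lm)'$, we see that $(E_\mu)'$ is a summand of $(E_\lm)'$. By Lemma~\ref{lemma:rank}, $\lm=\mu$.
\end{proof}

\section{Obstruction to extending a projective module}\label{obstruction}

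\subsection{Minimal complexes of projective modules}

\begin{lemma}\label{lemma:complex}
Let $X$ be a $G$-module projective over $G_1T$ and $C$ be its minimal tilting complex. Then all terms of $C$ are projective over $G_1T$.
\end{lemma}
\begin{proof}
Suppose the contrary and choose a maximal $\kappa$ such that $T(\kappa)$ occurs in $C$ and is not projective.
By~\ref{T1}, there is a simple root $\alpha$ with $c=\langle\kappa,\alpha^\vee\rangle\le p-2$. Let $e$ be its root vector.
For a $G$-module $Y$, consider the complex
$$
K(Y):\quad\cdots\stackrel{e}\longrightarrow Y_{\kappa-(p-1)\alpha}\stackrel{e^{p-1}}\longrightarrow Y_\kappa\stackrel{e}\longrightarrow Y_{\kappa+\alpha}
\stackrel{e^{p-1}}\longrightarrow Y_{\kappa+p\alpha}\stackrel{e}\longrightarrow\cdots
$$
with $Y_\kappa$ in degree $0$. The functor $K$ is exact, and $K(Y)$ is acyclic if $Y$ is free over $k[e]/(e^p)$.

For tilting $Y$, the sum $\bigoplus_iY_{\kappa+i\alpha}$ is a tilting $\SL_2$-module. Its indecomposable summands are either free over $k[e]/(e^p)$
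or simple with highest weight $c'\le p-2$. A summand of the second kind meets only the terms $Y_\kappa$ and $Y_{\kappa+\alpha}$.
It contributes $k$ to $H^0$ if $c'=c$ and contributes no cohomology otherwise. Hence $K(Y)$ has cohomology only in degree $0$.

If $T(\kappa')$ occurs in $C$ and $H^0K(T(\kappa'))\ne0$, then $T(\kappa')$ is not projective and $\kappa'\ge\kappa$. So $\kappa'=\kappa$,
and $H^0K(T(\kappa))$ is the highest weight line. Therefore the complex $H^0K(C)$ is nonzero, and its differential is zero by minimality.
However, it computes the cohomology of the acyclic complex $K(X)$. This is a contradiction.
\end{proof}

\subsection{The criterion}

\begin{theorem}\label{theorem:criterion}
Let $n\ge p$, $\eta$ be a partition with $\eta_1<p$ and $\theta=\eta+p(1^p)$. Suppose that $\zeta\ne\theta$ is a partition
with $\zeta_1<3p$ and $[E_\zeta:Q_\theta]=1$. Then $\zeta$ is restricted and $Q_\zeta$ is not the restriction of a $G$-module.
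\end{theorem}
\begin{proof}
We have $|\zeta|=|\eta|+p^2$. Let $\lm=\mu+p\nu$ be any partition of this size with $\mu$ restricted and $\nu\ne0$.
By~(\ref{eq:twist}) and Lemma~\ref{lemma:small},
\begin{equation}\label{eq:nonres}
M_\eta(E_\lm)=T(\nu)\text{ if }\mu=\eta,\qquad M_\eta(E_\lm)=0\text{ otherwise}.
\end{equation}
The module $M=M_\eta(E_\zeta)$ is polynomial of degree $p$. The entries of its weights are at most $2$, and $\dim M_{(1^p)}=1$.
Only a row and a column have a single standard tableau. Hence
\begin{equation}\label{eq:ext}
M={\textstyle\bigwedge^p}V\ \text{ if the character of $M$ is a sum of Weyl characters.}
\end{equation}
If $\zeta$ were not restricted, then~(\ref{eq:nonres}) and~(\ref{eq:ext}) would give $\zeta=\theta$. So $\zeta$ is restricted.

Suppose that a $G$-module $X$ restricts to $Q_\zeta$. Let $C$ be its minimal tilting complex.
By~\ref{T4} and Lemma~\ref{lemma:complex}, the terms of $C$ are sums of modules $E_\lm$ with $\lm\le\zeta$ dominant. These $\lm$ are partitions of $|\zeta|$.
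The terms and the cohomology of $C$ are injective over $G_1$, so $C$ splits over $G_1$.
Consequently, $M_\mu(C)$ is exact for $\mu\ne\zeta$, and $M_\zeta(C)$ has one-dimensional cohomology lying in degree $0$.

First let $\mu$ be restricted with $|\mu|=|\zeta|$. Then $M_\mu(E_\lm)=0$ for every other partition $\lm$ of this size.
This follows from Lemma~\ref{lemma:small} if $\lm$ is restricted and from~(\ref{eq:poly}) and~(\ref{eq:twist}) if it is not.
By minimality, $M_\mu(C)$ has zero differential. Therefore $E_\zeta$ occurs in $C$ once, in degree $0$, and no other $E_\lm$ with restricted $\lm$ occurs.

Now consider the exact complex $D=M_\eta(C)$. By~(\ref{eq:nonres}), it consists of tilting modules, except for the summand $M$ of $D^0$.
Let $Y$ and $Y'$ be the kernel and the image of $D^0\to D^1$. The module $Y$ has a finite left resolution by tilting modules, so it has a good filtration.
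Dually, $Y'$ has a Weyl filtration. Thus $\Ext^1_G(Y',Y)=0$ and $D^0\simeq Y\oplus Y'$.
Each indecomposable summand of $M$ therefore has a good filtration or a Weyl filtration. By~(\ref{eq:ext}), $M=\bigwedge^pV$.

It follows that $D$ consists of tilting modules and so is contractible. Applying a contracting homotopy to the identity of $M$,
we find a component $f$ of the differential of $C$, between $E_\zeta$ and some $E_\lm$, such that $M_\eta(f)$ is an isomorphism.
By~(\ref{eq:nonres}), $\lm=\theta$. The contravariant duality fixes tilting modules and transposes $c_\theta$.
So by Lemma~\ref{lemma:image}, both $f$ and its dual induce isomorphisms between the one-dimensional images of $c_\theta$.
Their composition $E_\theta\to E_\zeta\to E_\theta$ is then nonzero on the highest weight line. Hence $\zeta=\theta$, a contradiction.
\end{proof}

\section{Bott-Samelson modules and galleries}\label{galleries}

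\subsection{Singular vectors}
Let $B_d=\St\otimes V^{\otimes d}$, with the factors numbered $0,\ldots,d$. By~\ref{T1}, it is a sum of modules $E_\lm$ with $\lm$ a partition of $d$.
Let $\Omega_{s's}$ denote the action of $\sum e_{ab}\otimes e_{ba}$ on factors $s'$ and $s$, where $e_{ab}$ are the matrix units.
The operators $X_s=\sum_{s'<s}\Omega_{s's}$ and the permutations of the last $d$ factors define an action of the degenerate affine Hecke algebra commuting with $G$.
The eigenvalues of $X_s$ lie in $\{0,\ldots,p-1\}$. We call the elements of this set {\it colours} and sequences of colours {\it words}.

Let $R$ be the Khovanov-Lauda-Rouquier algebra~\cite{KL,Rouquier} on $d$ strands for the quiver with arrows
$$
c\to c-1\quad(0<c<p),\qquad p-1\to0.
$$
It has generators $1_\bi$, $x_s$, $\psi_s$ and an anti-involution $*$ fixing them.
By the theorem of Brundan and Kleshchev~\cite{BK} and Rouquier~\cite{Rouquier}, the algebra of operators on $B_d$ just described is a quotient of $R$.
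Here $1_\bi$ projects onto the generalized eigenspace of $(X_1,\ldots,X_d)$ with eigenvalues $\bi$, we have $x_s1_\bi=(X_s-i_s)1_\bi$, and $\psi_s$ lies in the algebra
generated by $(s,s+1)$ and $X_1,\ldots,X_d$. The orientation of the quiver does not matter, since reversing an arrow amounts to changing the signs of some $\psi_s1_\bi$.
We call the modules $1_\bi B_d$ {\it Bott-Samelson modules}.

Let $\beta$ be a composition of $d$. We give the boxes in each row of its diagram the colours $0,1,2,\ldots$ modulo $p$, and we order the rows from bottom to top.
An ordering of the boxes is {\it standard} if it increases along the rows. Its sequence of colours is its {\it word}.
Let $\gamma_0$ be the ordering that reads the rows one after another and $\br$ be its word.
The standard orderings are $\gamma_0w$, where $w$ runs over the shuffles of the rows. We set $N_\beta=(B_d)^\n_{\sigma+\beta}$.

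\begin{lemma}\label{lemma:singular}
The $R$-module $N_\beta$ is defined by one generator $v$ and the relations $1_\br v=v$, $x_sv=0$ for all $s$, and $\psi_sv=0$ whenever
the boxes $s$ and $s+1$ of $\gamma_0$ lie in one row. The dimension of $1_\bi N_\beta$ is the number of standard orderings with word $\bi$.
\end{lemma}
\begin{proof}
We identify $N_\beta$ with $(V^{\otimes d})_\beta$ by Lemma~\ref{lemma:top}. Let $v$ be the basis tensor with weakly decreasing indices $a_1\ge\cdots\ge a_d$.
It generates $N_\beta$ under the symmetric group. For a singular vector, the action of $e_{ab}$ with $a<b$ on factor $0$ is minus its action on the other factors. This gives
$$
\Omega_{0s}v=(\sigma_{a_s}+1-a_s)v-\sum_{s':\,a_{s'}>a_s}(s',s)v.
$$
The scalar is zero in $k$. Hence $X_sv=|\{s'<s:a_{s'}=a_s\}|\,v$, which proves the first two relations.
If $s$ and $s+1$ lie in one row, then $\psi_sv\in kv$. As $\psi_s$ changes the word, $\psi_sv=0$.
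By the basis theorem for $R$, the module defined by these relations is spanned by the elements $\psi_wv$ with $w$ a shuffle. Their number is $\dim N_\beta$.
\end{proof}

\subsection{Localization}
We now fix integers $a$ and $r$ with $2\le a+1<r\le p$, assume that $n\ge p+r$ and set
$$
\eta=(2^{a+1},1^{r-a-1}),\qquad\theta=\eta+p(1^p),\qquad\beta=(\eta,p^p,0,\ldots,0),\qquad d=|\beta|.
$$
Thus $\beta=\eta+p\nu$ for a permutation $\nu$ of $(1^p,0,\ldots,0)$, and $[X:Q_\beta]=[X:Q_\theta]$ for all $X$.
We call the rows of length $p$ {\it full} and number them $1,\ldots,p$ from the bottom. The other nonempty rows are called {\it upper}.
An upper row is {\it long} if it has length $2$.

Let $S$ be the polynomial ring over $k$ with one variable $z_A$ of degree $1$ for each nonempty row $A$, and $\m$ be the ideal generated by these variables.
Consider functions on standard orderings with values in the field of fractions of $S$. For an ordering $\gamma$, let $i_s$ be the colour of its $s^{th}$ box,
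$x_s$ be the variable of the row of this box and $\gamma s$ be the ordering with boxes $s$ and $s+1$ interchanged.
We let $1_\bi$ restrict functions to orderings with word $\bi$, let $x_s$ act by multiplication and set
\begin{equation}\label{eq:psi}
(\psi_sf)(\gamma)=\begin{cases}
(f(\gamma s)-f(\gamma))/(x_s-x_{s+1})&\text{if }i_s=i_{s+1};\\
(x_s-x_{s+1})f(\gamma s)&\text{if }i_{s+1}\to i_s;\\
f(\gamma s)&\text{otherwise}.
\end{cases}
\end{equation}
These are the formulas of the polynomial representation of $R$. As boxes of one colour lie in different rows, they define an action on the functions on all orderings.
If $\gamma$ is standard and $\gamma s$ is not, then the second case applies and $x_s=x_{s+1}$.
So the action descends to the functions on standard orderings.

Let $f_0$ be the characteristic function of $\gamma_0$ and $\N$ be the $S\otimes R$-module it generates.
This module is spanned over $S$ by the homogeneous functions $\psi_wf_0$ with $w$ a shuffle.
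Such a function is nonzero at $\gamma_0w$ and is supported on orderings $\gamma_0w'$ with $w'\le w$.
Hence these functions form an $S$-basis. By Lemma~\ref{lemma:singular},
$$
N:=N_\beta\simeq\N/\m\N.
$$

\subsection{Rounds and galleries}
A {\it round} $(a_0,\ldots,a_{p-1})$ is the word $0^{a_0}1^{a_1}\cdots(p-1)^{a_{p-1}}$. Its subwords $c^{a_c}$ are its {\it blocks}.
Let $\bi$ be a word written as a sequence of rounds. A {\it gallery} for $\bi$ is a standard ordering with word $\bi$, taken up to permutations inside the blocks.
It is determined by the numbers $\tau_A(c)$, where $\tau_A(c)$ is the round containing the box of colour $c$ in row $A$.

Let $\psi_\bi$ correspond to the longest permutation preserving the blocks and $x_\bi$ be the product of the staircase monomials of the blocks.
For a suitable sign, $\epsilon_\bi=\pm\psi_\bi x_\bi1_\bi$ is the nil-Hecke idempotent, and $1_\bi$ is a sum of orthogonal idempotents equivalent to it.
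The module $\epsilon_\bi\N=\psi_\bi1_\bi\N$ consists of the elements of $1_\bi\N$ that are symmetric in each block. We regard them as functions on galleries.

For a gallery $\gamma$ and different rows $A$ and $B$, we set
$$
d_\gamma(A,B)=|\{c\to c':\tau_B(c')\le\tau_A(c)\}|-|\{c:\tau_B(c)\le\tau_A(c)\}|,
$$
where only existing boxes are counted.

\begin{lemma}\label{lemma:basis}
The module $\epsilon_\bi\N$ has a homogeneous $S$-basis $\{b_\gamma\}$ indexed by the galleries, with
$b_\gamma(\gamma)=\prod_{A<B}(z_B-z_A)^{d_\gamma(A,B)}$.
\end{lemma}
\begin{proof}
Represent $\gamma$ by the ordering $\gamma_0w$ in which the rows decrease inside each block. We can choose the reduced expression of $w$
so that $b_\gamma=\psi_wf_0$ lies in the image of $\psi_\bi$. These functions are part of a basis of $\N$ and their number is the rank of $\epsilon_\bi\N$.
By~(\ref{eq:psi}), each inversion of $w$ between rows $A<B$ contributes to $b_\gamma(\gamma)$ the factor $z_B-z_A$ if there is an arrow from the colour in $A$ to the colour in $B$,
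the inverse factor if the colours are equal, and $1$ otherwise.
\end{proof}

We need the following two sequences of rounds:
\begin{itemize}
\item $\bd$ consists of $(p,\ldots,p)$ and $(r,a+1,0,\ldots,0)$;
\item $\bj$ consists of $p$ rounds $(1,\ldots,1)$ followed by $(r,a+1,0,\ldots,0)$.
\end{itemize}
There is one gallery for $\bd$. Its basis function $f_\bd$ has the value $C=\prod(z_B-z_A)^{-1}$, where the product runs over upper rows $A<B$.
There are $p!$ galleries for $\bj$, and all their basis functions have degree $\deg C$. Let $f_\bj$ be the basis function of the gallery with the full rows in increasing order.
It is supported on this gallery and has the value $C$ there.

The symmetric group $\Sigma$ of the full rows acts on functions by permuting these rows and their variables simultaneously. This action commutes with $R$.

\begin{lemma}\label{lemma:generate}
The group $\Sigma$ preserves $\N$, the functions $gf_\bj$ with $g\in\Sigma$ form a basis of $\epsilon_\bj\N$, and $f_\bj$ generates $\N$ over $S\otimes R$.
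\end{lemma}
\begin{proof}
Let $w$ interchange the full rows $l$ and $l+1$ in $\gamma_0$. The function $\psi_wf_0$ is supported on $\gamma_0$ and $\gamma_0w$ and equals $1$ at $\gamma_0w$.
Its value at $\gamma_0$ is a homogeneous rational function of degree $0$ in $z_l-z_{l+1}$, that is, a constant.
So $(l,l+1)f_0\in\N$, which proves the first claim. The second follows by comparing degrees and ranks.

Denote the upper rows by $U_1<\cdots<U_r$. Let $x_{[s]}$ be the operator $x$ at the $s^{th}$ letter $0$ of the last round of $\bj$.
Multiplying $f_\bj$ by $\prod_{s<s'}(z_{U_{s'}}-x_{[s]})$ gives the characteristic function of those orderings in its support
in which these letters come from $U_1,\ldots,U_r$ in this order. We now move the letters $1$ to the left so as to obtain the word $\br$.
Only the third case of~(\ref{eq:psi}) occurs, and the result is $f_0$.
\end{proof}

\subsection{Splitting and merging}
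We describe two ways to construct new elements of $\N$. To {\it merge} two consecutive rounds means to replace them by their sum.
A gallery $\gamma'$ for the original word then gives a gallery $\gamma$ for the new one. The reverse operation on words is called {\it splitting}.

\begin{lemma}\label{lemma:merge}
Let $\bi$ be obtained from $\bi'$ by merging the rounds $q$ and $q+1$.
\begin{enumerate}
\item\label{split} If $f\in\epsilon_\bi\N$, then the function $\gamma'\mapsto f(\gamma)$ belongs to $\epsilon_{\bi'}Rf$.
\item\label{merge} Let $f\in\epsilon_{\bi'}\N$ and $\mathcal A$ be a set of rows. Suppose that $f$ is supported on galleries whose first $q$ rounds consist exactly of the rows in $\mathcal A$.
Then $\epsilon_\bi Rf$ contains the function
$$
\gamma\mapsto f(\gamma')\prod_{A\in\mathcal A,\;B\notin\mathcal A}(z_B-z_A)^{d_\gamma(A,B)},
$$
where $\gamma'$ runs over these galleries, extended by zero.
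\end{enumerate}
\end{lemma}
\begin{proof}
For~\ref{split}, we move the letters intended for round $q+1$ to the right past letters of greater colours. As all arrows decrease the colour, only the third case of~(\ref{eq:psi}) occurs.

For~\ref{merge}, we move the letters of round $q+1$ to the left past the letters of greater colours in round $q$. Each arrow between crossing letters contributes $z_B-z_A$.
Then we join each pair of adjacent blocks of one colour by applying $\psi_w$ for their longest shuffle $w$.
This divides the function by the product of the $z_B-z_A$ over the pairs of letters from the two blocks and sums the result over all shuffles.
By the assumption on the support, at most one term of this sum is nonzero.
\end{proof}

\subsection{The bilinear form}
For an ordering $\gamma$, let $\Pi(\gamma)$ be the product of $x_s-x_{s'}$ over all $s<s'$ such that boxes $s$ and $s'$ lie in different rows and either $i_{s'}=i_s$ or $i_{s'}\to i_s$.
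We set
$$
\langle f,g\rangle=C_0\sum_\gamma\frac{f(\gamma)g(\gamma)}{\Pi(\gamma)},
$$
where the nonzero rational function $C_0$ is chosen below. We have $\Pi(\gamma)=-\Pi(\gamma s)$ in the first case of~(\ref{eq:psi})
and $\Pi(\gamma)=(x_s-x_{s+1})\Pi(\gamma s)$ in the second, if $\gamma s$ is standard. For unlinked colours, $\Pi(\gamma)=\Pi(\gamma s)$.
Hence the generators of $R$ are self-adjoint.

For $f,g\in\epsilon_\bi\N$, we set $(f,g)=\langle f,x_\bi g\rangle$. Summing over the permutations of the blocks cancels the factors of $\Pi$ lying inside the blocks.
Comparing the remaining factors with the definition of $d_\gamma$, we get
\begin{equation}\label{eq:form}
(f,g)=\pm C_1\sum_{\text{galleries }\gamma}\frac{f(\gamma)g(\gamma)}{\omega(\gamma)},\qquad\omega(\gamma)=\prod_{A\ne B}(z_B-z_A)^{d_\gamma(A,B)}.
\end{equation}
Here the sign depends only on $\bi$, and $C_1$ is $C_0$ divided by the product of $(z_A-z_B)^2$ over all unordered pairs of boxes of equal colour, $A$ and $B$ being their rows.

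For all galleries for $\bj$ and $\bd$, the function $\omega$ has the same value $\omega_0$. Indeed, $d_\gamma(A,B)=0$ if $A$ is full,
$d_\gamma(A,B)=-1$ if $A$ is upper and $B$ is full, and for two upper rows $d_\gamma(A,B)$ is a number $d^0(A,B)$ depending only on their lengths.
We choose $C_0$ so that $C_1=\omega_0/C^2$. Up to a common sign, the basis $\{gf_\bj\}$ is then orthonormal.
For $g\in\N$, we get $\langle f_\bj,g\rangle=\pm(f_\bj,\psi_\bj1_\bj g)\in S$. By Lemma~\ref{lemma:generate}, the form $\langle\,,\rangle$ takes values in $S$ on $\N$.
So both forms descend to $N$.

\begin{proposition}\label{proposition:compare}
\begin{enumerate}
\item\label{compare:1} The kernel of $c_\beta$ on $N$ is the radical of $\langle\,,\rangle$. Consequently, $[\epsilon_\bi B_d:Q_\theta]$ is the rank of $(\,,)$ on $\epsilon_\bi N$.
\item\label{compare:2} The action of $\Sigma$ on $N$ commutes with all $G$-endomorphisms of $B_d$.
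\end{enumerate}
\end{proposition}
\begin{proof}
First we determine $M_\eta(1_\bj B_d)$. By Lemma~\ref{lemma:singular}, the $\n$-invariants of $1_{01\cdots(p-1)}B_p$ have dimension $n$
and highest weight $\sigma+(p,0,\ldots,0)$. So this module is $\St\otimes V^{(1)}$. As the Lie algebra acts trivially on Frobenius twists, we obtain
$$
1_\bj B_d\simeq(1_{0^r1^{a+1}}B_{|\eta|})\otimes(V^{\otimes p})^{(1)}.
$$
By the same lemma, the first factor has highest weight $\sigma+\eta$ with multiplicity $r!(a+1)!$. Hence
\begin{equation}\label{eq:regular}
M_\eta(1_\bj B_d)\simeq(V^{\otimes p})^{\oplus r!(a+1)!}.
\end{equation}
The $\nu$-weight space of this module has the same dimension as $1_\bj N$. So $c_\beta$ is injective on $1_\bj N$.

\ref{compare:1} Let $N^\circ$ be the largest submodule of $N$ annihilated by $1_\bj$. We have just seen that $\ker c_\beta\subset N^\circ$.
The kernel of $c_\beta$ is the radical of the restriction to $N$ of the contravariant form of $B_d$.
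The generators of the Hecke algebra and $1_\bj$ are self-adjoint for this form, and $1_\bj N$ generates $N$ by Lemma~\ref{lemma:generate}.
Thus $N^\circ\subset\ker c_\beta$. The form $\langle\,,\rangle$ is nondegenerate on $1_\bj N$ because $(\,,)$ is nondegenerate on $\epsilon_\bj N$.
So the same argument shows that its radical is also $N^\circ$. The last claim follows from Lemma~\ref{lemma:image} and $\epsilon_\bi^*N=x_\bi\epsilon_\bi N$.

\ref{compare:2} Let $H$ be the Levi subgroup generated by $T$ and the group $\GL_p$ of the full rows.
The highest weight vector of $E_\eta$ generates a Steinberg module over $H$, which is simple over the Frobenius kernel of $H$.
Hence the $G_1$-submodule $Z_\eta\subset E_\eta$ generated by this vector is $H$-stable, and so is its socle $L_\eta$.
Thus $H$ acts on $\Hom_{G_1}(Z_\eta,B_d)$, and the permutation matrices of $\GL_p$ preserve its $p\nu$-weight space, which is $N$.
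They commute with all $G$-endomorphisms of $B_d$. By~(\ref{eq:regular}), they are linearly independent already on the quotient $M_\eta(B_d)_\nu$.
On the other hand, $\dim\End_RN\le\dim\epsilon_\bj N=p!$ by Lemma~\ref{lemma:generate}. So they span $\End_RN$, which contains the operators of $\Sigma$.
\end{proof}

\section{Decomposition of a Bott-Samelson module}\label{decomposition}

\subsection{Choice of the word}
We call a prime $p$ {\it admissible} if there are integers $m,a\ge2$ such that
\begin{equation}\label{eq:admissible}
2(a+m)<p,\qquad(2m-1)(a+m)\equiv-1\pmod p.
\end{equation}
We fix such integers and set $b=p-a-2m$, $r=b+2$ and $j=m+2$. Then $a<b$ and $r<p$.
From now on, $\bi$ denotes the sequence of three rounds
$$
(j+1,j+1,j,\ldots,j),\qquad(p-j+1,p-j,\ldots,p-j),\qquad(b,a,0,\ldots,0),
$$
and $E=\epsilon_\bi B_d$.

In a gallery for $\bi$, the first round contains a set $I$ of $j$ full rows and the first two boxes of one more row.
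There is one long row $A_1$ lying entirely in the first two rounds, and one other upper row $A_2$ that has its first box, and no other, in the second round.
The remaining boxes of the upper rows form the third round. We distinguish two kinds of galleries.
\begin{itemize}
\item {\it First kind}: the additional row of the first round is a full row $i\notin I$, and $A_1$ lies in the second round.
\item {\it Second kind}: the additional row is $A_1$.
\end{itemize}
Let $I'$ be the set of the full rows lying entirely in the second round. We write $[\mathcal P]=1$ if $\mathcal P$ is true and $[\mathcal P]=0$ otherwise.
For galleries of the first kind, the definition of $d_\gamma$ gives
$$
\renewcommand\arraystretch{1.3}
\begin{array}{c|c|l}
A&B&d_\gamma(A,B)\\ \hline
\text{full}&\text{full}&[A\in I,\,B=i]+[A=i,\,B\in I']\\
\text{full}&\text{upper}&[A\notin I,\,B\in\{A_1,A_2\}]+[A=i,\,B=A_1]\\
\text{upper}&\text{full}&-1\\
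\text{upper}&\text{upper}&d^0(A,B)+[A=A_1,\,B\text{ long}]+[A=A_2,\,B\ne A_1]
\end{array}
$$
For the second kind, the first entry is $0$, the second is $[B=A_1]+[A\notin I,\,B=A_2]$ and the fourth is unchanged.

On galleries of the first kind, we define the functions
$$
t=z_i,\qquad u=z_{A_1},\qquad v=z_{A_2},\qquad D_l=[l\in I'](t-z_l)\quad(l=1,\ldots,p),
$$
$$
P=(u-t)\prod_{l\notin I}\chi(z_l),\quad\text{where }\chi(z)=(u-z)(v-z)
$$
and $l$ runs over full rows. Let $g_0$ be equal to $CP$ on galleries of the first kind and to zero on the others.

\subsection{Basis in small degrees}
Let $N^{(s)}$ denote the part of $\epsilon_\bi N$ of degree $\deg g_0+s$.

\begin{lemma}\label{lemma:low}
\begin{enumerate}
\item\label{low:1} The module $\epsilon_\bi Rf_\bd$ contains $Fg_0$ for every $F\in k[t,u,v]$, and $\epsilon_\bi\N$ contains all $D_lg_0$.
\item\label{low:2} We have $N^{(s)}=0$ for $s<0$ and $N^{(0)}=kg_0$. The elements $tg_0,ug_0,vg_0,D_1g_0,\ldots,D_pg_0$ form a basis of $N^{(1)}$.
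\end{enumerate}
\end{lemma}
\begin{proof}
\ref{low:1} We use Lemma~\ref{lemma:merge}. Split the two rounds of $\bd$ into the four rounds
$$
(j+1,j+1,j,\ldots,j),\quad(p-j-1,p-j-1,p-j,\ldots,p-j),\quad(2,1,0,\ldots,0),\quad(b,a,0,\ldots,0).
$$
This turns $f_\bd$ into the constant function $C$. Merging the second and third rounds, with $\mathcal A$ the set of full rows, gives $g_0$ by the second line of the table.
On galleries of the first kind, $t$, $u$ and $v$ are linear combinations of the sums of the $x_s$ over blocks. This proves the first claim.

Next consider the rounds $(p-1,\ldots,p-1)$, $(1,\ldots,1)$, $(r,a+1,0,\ldots,0)$. The basis function of the gallery whose second round is the full row $p$
is supported on this gallery and equals $C$. Applying $\Sigma$, we can replace $p$ by any full row $l$. Split $(j+1,j+1,j,\ldots,j)$ off the first round and merge the remainder with row $l$.
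By the first line of the table, we get $-CD_l$. Splitting and merging the last round as before gives $-D_lg_0$.

\ref{low:2} By Lemma~\ref{lemma:basis} and the table, for a gallery of the first kind $\deg b_\gamma-\deg g_0$ equals
$$
|\{l\in I:l<i\}|+|\{l\in I':l>i\}|+|\{B:B>A_1\}|+|\{B\ne A_1:B>A_2\}|.
$$
The sum of the first two terms equals $0$ for one pair $(I,i)$ and equals $1$ for $(p-j)+(j+1)$ pairs.
The sum of the last two terms equals $0$ for one pair $(A_1,A_2)$ and equals $1$ for two pairs.
For the second kind, $\deg b_\gamma-\deg g_0\ge(2p-j)-(2(p-j)+1)=j-1\ge3$.
Hence $N^{(s)}=0$ for $s<0$, $N^{(0)}=kg_0$ and $\dim N^{(1)}=p+3$.

It remains to prove linear independence. Suppose that $Fg_0\in\m\N$ for some
$$
F=\alpha t+\alpha'u+\alpha''v+\sum\alpha_lD_l
$$
with coefficients in $k$. By degree, $Fg_0\in Sg_0$, so $F$ takes the same value on all galleries of the first kind.
The coefficient of $z_l$ in this value is $0$ if $l\in I$ and $-\alpha_l$ if $l\in I'$. Thus all $\alpha_l=0$. Varying $i$, $A_1$ and $A_2$, we get $\alpha=\alpha'=\alpha''=0$.
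\end{proof}

\subsection{The Gram matrix}
For $F\in k[u,v]$, we set
$$
\phi(F)=\text{the coefficient of }u^av^{b+1}\text{ in }\frac{(v-u)F}{(1-u)^{m+2}(1-v)^{m+1}}.
$$
Let $y=u+v-t$. For a linear form $F$ in $y,u,v$, let $\tilde F$ be its value at $y=1$. We also set $\tilde D_l=uv$.

\begin{lemma}\label{lemma:gram}
On $N$, we have $(N^{(s)},N^{(s')})=0$ unless $s+s'=2$. Up to a common sign, for $F,F'\in\{y,u,v,D_1,\ldots,D_p\}$,
$$
(Fg_0,F'g_0)=\phi(\tilde F\tilde F')-[F=F'=D_l\text{ for some }l]\;\phi\big(u(1-u)v(1-v)\big).
$$
\end{lemma}
\begin{proof}
By the table, for galleries of the first kind we have $\omega=\omega_0P\Pi_1\Pi_2$, where
$$
\Pi_1=\prod_{l\in I}(t-z_l)\prod_{l\in I'}(z_l-t),\qquad\Pi_2=\prod_{B\ne A_1\text{ long}}(z_B-u)\prod_{B\ne A_1,A_2\text{ upper}}(z_B-v).
$$
So~(\ref{eq:form}) takes the form
\begin{equation}\label{eq:sum}
(Fg_0,F'g_0)=\pm\sum\frac{FF'P}{\Pi_1\Pi_2}.
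\end{equation}
The degree of $P/(\Pi_1\Pi_2)$ is $2(p-j)+1-(p-1)-(a+b)=-2$. As $(\,,)$ is homogeneous, this proves the first claim.

Write $FF'=F_0(t,u,v)\prod_lD_l^{n_l}$ and fix $A_1$ and $A_2$. Regarding $t$ as an independent variable, we set for $J\subset\{1,\ldots,p\}$
$$
\Phi_J=\frac{(u-t)F_0}{\chi(t)^j}\prod_{l\in J}\frac{[n_l=0]\,\chi(t)}{t-z_l}\prod_{l\notin J}\frac{(t-z_l)^{n_l}\chi(z_l)}{z_l-t}.
$$
Consider $\sum_{|J|\le j}\Phi_J$. It has degree at most $3-p$ in $t$, so it has no residue at infinity.
If $n_i>0$, then it is regular at $t=z_i$, and the terms of~(\ref{eq:sum}) with this $i$ vanish.
If $n_i=0$, then the residues of $\Phi_J$ and $\Phi_{J\cup\{i\}}$ at $t=z_i$ cancel for $i\notin J$.
There remain the sets $J=I$ of size $j$ not containing $i$, with residues $-FF'P/\Pi_1$.
Therefore $\sum_{I,i}FF'P/\Pi_1$ is the sum of the residues at $t=u$ and $t=v$.

The functions $\Phi_J$ with $|J|>j$ are regular at these two points, so we may sum over all $J$. This gives
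$(u-t)F_0\,\chi(t)^{-j}$ times a product over $l$ of polynomials, namely
$$
\frac{\chi(z_l)-\chi(t)}{z_l-t}=z_l-y\quad\text{if }n_l=0,\qquad-(t-z_l)^{n_l-1}\chi(z_l)\quad\text{if }n_l>0.
$$
We can now put $z_1=\cdots=z_p=0$. The factors for $n_l=0,1,2$ become $-y$, $-uv$ and $-uvt$ respectively.
Note that $u-t=y-v$, $\chi(t)=(y-u)(y-v)$ and $yt=uv-(y-u)(y-v)$. So up to a common sign, we obtain the coefficient of $y^{-1}$ in the expansion at infinity of
\begin{equation}\label{eq:res}
\frac{y^{p-2}F_1}{(y-u)^j(y-v)^{j-1}}.
\end{equation}
Here $F_1$ is the form of degree $4$ in $y,u,v$ whose value at $y=1$ is $\tilde F\tilde F'$, minus $u(1-u)v(1-v)$ if $F=F'=D_l$.
This coefficient is a form $F_2(u,v)$ of degree $a+b$.

It remains to sum $F_2/\Pi_2$ over $A_1$ and $A_2$. Multiply the numerator and the denominator by $u-v$. Then we can allow $A_1=A_2$ and sum over the $a+1$ long rows and the $b+2$ upper rows independently.
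By Lagrange interpolation, the result is the coefficient of $u^av^{b+1}$ in $(v-u)F_2$, up to a fixed sign. Putting $y=1$ in~(\ref{eq:res}) completes the proof.
\end{proof}

Let $\mathbf G$ be the Gram matrix of the form $\phi(FF')$ on $1,u,v,uv$ and $\mathbf G'$ be its upper left $3\times3$ submatrix.

\begin{lemma}\label{lemma:det}
We have $\phi(u(1-u)v(1-v))=0$, $\det\mathbf G\ne0$ and $\det\mathbf G'\ne0$ in $k$.
\end{lemma}
\begin{proof}
For positive integers $A,M$ with $3\le A+M<p$, let $\psi(F)$ be the coefficient of $u^A$ in $F/(1-u)^{M+1}$ divided by $\binom{A+M}M$. With $q=A+M-1$, we have
$$
\psi(1)=1,\quad\psi(u)=\frac A{q+1},\quad\psi(u^2)=\frac{A(A-1)}{(q+1)q},\quad\psi(u^3)=\frac{A(A-1)(A-2)}{(q+1)q(q-1)}.
$$
We set
$$
u_0=\frac{A-1}{q-1},\qquad\bar u=u-u_0,\qquad\xi=\frac{1-2u_0}{q+1},\qquad\pi=-\frac{u_0(1-u_0)}q.
$$
Substitution gives
\begin{equation}\label{eq:moments}
\psi(\bar u)=\xi,\quad\psi(\bar u^2)=\pi,\quad\psi(\bar u^3)=\pi\xi,\quad\psi(\bar u\,u(1-u))=0,\quad\xi^2-\pi=\frac{AM}{(q+1)^2q}\ne0.
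\end{equation}

Up to a nonzero factor, $\phi(F)=(\psi_1\otimes\psi_2)((v-u)F)$, where $\psi_1$ corresponds to $(A,M)=(a,m+1)$ and $\psi_2$ to $(A,M)=(b+1,m)$.
The values of $q$ are $q_1=a+m$ and $q_2=p-q_1$. In $k$, the values of $u_0$ are
$$
\frac{q_1-m-1}{q_1-1}\qquad\text{and}\qquad\frac{q_1+m}{q_1+1}.
$$
They coincide if and only if $(2m-1)q_1+1=0$, which is our assumption~(\ref{eq:admissible}). Their common value $u_0$ is not $0$ or $1$, as $a\ge2$ and $0<m<p$.
It is not $1/2$ either, as this would give both $q_1=2m+1$ and $q_1=1-2m$. Therefore
$$
v-u=\bar v-\bar u,\qquad\pi_1=-\pi_2=:\pi\ne0,\qquad\xi_1+\xi_2=\frac{2(1-2u_0)}{1-q_1^2}\ne0.
$$
The first claim now follows from the fourth formula of~(\ref{eq:moments}).

To calculate the determinants, we use the basis $1,\bar u,\bar v,\bar u\bar v$. By~(\ref{eq:moments}), in degrees at most $3$ the functionals $\psi_1$ and $\psi_2$
factor through $k[\bar u]/(\bar u^2-\pi)$ and $k[\bar v]/(\bar v^2+\pi)$, and they define nondegenerate forms on these algebras.
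Multiplication by $\bar v-\bar u$ on their tensor product has determinant $4\pi^2$. Hence $\det\mathbf G\ne0$. The matrix $\mathbf G'$ becomes
$$
\begin{pmatrix}
\xi_2-\xi_1&\xi_1\xi_2-\pi&-\xi_1\xi_2-\pi\\
\xi_1\xi_2-\pi&\pi(\xi_2-\xi_1)&-\pi(\xi_1+\xi_2)\\
-\xi_1\xi_2-\pi&-\pi(\xi_1+\xi_2)&-\pi(\xi_2-\xi_1)
\end{pmatrix}.
$$
Its determinant is $2\pi(\xi_1+\xi_2)(\xi_1^2-\pi)(\xi_2^2+\pi)\ne0$.
\end{proof}

\subsection{The two multiplicities}

\begin{theorem}\label{theorem:mult}
We have $[E:Q_\theta]=6$, whereas $E_\theta$ occurs as a direct summand of the $G$-module $E$ exactly $5$ times.
\end{theorem}
\begin{proof}
By Lemmas~\ref{lemma:low}--\ref{lemma:det}, the form $(\,,)$ on $N^{(1)}$ is the pull-back of $\mathbf G$ along the surjection $Fg_0\mapsto\tilde F$. So it has rank $4$.
By~(\ref{eq:sum}), $(g_0,FF'g_0)=(Fg_0,F'g_0)$ for linear forms $F,F'$ in $t,u,v$. Hence the pairing of $N^{(0)}$ with $N^{(2)}$ has rank $1$.
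The total rank is $1+4+1=6$, and Proposition~\ref{proposition:compare}\ref{compare:1} gives the first claim.

A composition has a standard ordering with word $\bd$ if and only if it is the sum of a permutation of $\eta$ and a permutation of $p(1^p)$.
By Lemma~\ref{lemma:singular}, $\epsilon_\bd B_d$ has highest weight $\sigma+\theta$, so $E_\theta$ is its summand.
We have $M_\eta(E_\theta)=\bigwedge^pV$ by~(\ref{eq:twist}) and $\epsilon_\bd N=kf_\bd$.
Therefore $f_\bd$ spans $(E_\theta)^\n_{\sigma+\beta}$ and $c_\beta(f_\bd)\ne0$.

{\it Lower bound.} By Lemma~\ref{lemma:low}\ref{low:1} and $\det\mathbf G'\ne0$, the form has rank at least $1+3+1$ on $\epsilon_\bi Rf_\bd$.
Choose $h_1,\ldots,h_5\in\epsilon_\bi R\epsilon_\bd$ such that the Gram matrix of the vectors $h_sf_\bd$ is invertible, and set
$h'_s=\psi_\bd1_\bd h_s^*x_\bi\epsilon_\bi\in\epsilon_\bd R\epsilon_\bi$. Then
$$
(h_sf_\bd,h_{s'}f_\bd)=\pm(f_\bd,h'_sh_{s'}f_\bd).
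$$
So the scalars by which the $h'_sh_{s'}$ act on $f_\bd$ form an invertible matrix.
The action on $f_\bd$ is the residue map of the local algebra $\End_G(E_\theta)$.
Hence the $h_s$ and $h'_s$ define $G$-homomorphisms $E_\theta^{\oplus5}\to E\to E_\theta^{\oplus5}$ whose composition is an automorphism.

{\it Upper bound.} Suppose that $E_\theta^{\oplus6}$ is a summand of $E$. Then the six-dimensional space $c_\beta(\epsilon_\bi N)$ is spanned by the images of $f_\bd$ under $G$-homomorphisms $E_\theta\to E$.
As $f_\bd$ is fixed by $\Sigma$, so are these vectors, by Proposition~\ref{proposition:compare}\ref{compare:2}.
The action of $\Sigma$ and the kernel of $c_\beta$ are compatible with the grading.
So the $\Sigma$-invariants of $N^{(1)}$ must map onto a four-dimensional space.
These invariants are spanned by $tg_0$, $ug_0$, $vg_0$ and $(D_1+\cdots+D_p)g_0$.
The last vector lies in the radical, since $\tilde D_1+\cdots+\tilde D_p=puv=0$. This is a contradiction.
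\end{proof}

\section{Projective modules without a group structure}\label{final}

\subsection{The main theorem}

\begin{theorem}\label{theorem:main}
Let $p$ be an admissible prime, $n\ge p$ and $G=\SL_n(k)$, where $k$ has characteristic $p$.
Then there is a projective indecomposable $G_1$-module that is not the restriction of any rational $G$-module.

All primes $p\ge13$ with $p\equiv1\pmod3$ and all sufficiently large primes are admissible.
\end{theorem}
\begin{proof}
First we work with a general linear group of rank at least $p+r$. As $[E_\theta:Q_\theta]=1$, Theorem~\ref{theorem:mult} shows that $E$ has a summand $E_\zeta$
with $\zeta\ne\theta$ and $[E_\zeta:Q_\theta]=1$. By Lemma~\ref{lemma:singular}, the diagram of $\zeta$ has a standard ordering with word $\bi$.
The colour $p-1$ occurs in only two blocks of $\bi$, so $\zeta_1<3p$.
The partition $\theta$ has $p$ parts. By Lemma~\ref{lemma:rank}, $\zeta$ has at most $p$ parts and $[E_\zeta:Q_\theta]=1$ for $\GL_n$ with any $n\ge p$.
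By Theorem~\ref{theorem:criterion}, $\zeta$ is restricted and $Q_\zeta$ does not extend to $\GL_n$.

Now let $G=\SL_n$ and $T$ be its diagonal torus. The restriction of $Q_\zeta$ to $G_1$ is projective indecomposable. Suppose that it extends to a $G$-module $X$.
The one-dimensional $G$-module $\Hom_{G_1}(L_\zeta,X)$ is trivial, so $X\simeq Q_\zeta$ over $G_1T$.
Letting the scalar matrices act on $X$ as they act on $Q_\zeta$, we get an extension of $Q_\zeta$ to $\GL_n$. This is a contradiction.

If $p\equiv1\pmod3$ and $p\ge13$, then $m=2$ and $a=(p-7)/3$ satisfy~(\ref{eq:admissible}).
In general, consider the congruence $(2m-1)q\equiv-1\pmod p$ with $2\le m\le p/8$ and $p/4\le q<p/2$.
It says that the point $(m-\frac12,q)$ of a box modulo $p$ lies on the hyperbola $xy=-\frac12$.
By the Weil bound for Kloosterman sums, the number of such points is $p/32+O(\sqrt p\,\log^2p)$; see~\cite{Shparlinski}.
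So for large $p$ there is a solution, and we take $a=q-m$.
\end{proof}

\begin{corollary}\label{corollary:1}
Let $p$ be admissible and $G$ be a simply connected semisimple group whose Dynkin diagram contains a subdiagram of type $A_{p-1}$.
Then some projective indecomposable $G_1$-module does not extend to $G$.
For $G=\SL_n$, the proportion of those that do extend is at most $(1-p^{1-p})^{\lfloor n/p\rfloor}$.
\end{corollary}
\begin{proof}
The projective indecomposable $G_1$-modules are the restrictions of the projective indecomposable $G_1T$-modules $Q_\lm$ with highest weights $(p-1)\rho+\lm$,
where $\lm$ is a restricted weight. Let $H$ be the Levi subgroup of the subdiagram. Suppose that $\lm$ agrees with $\zeta$ on its derived group $\SL_p$.
By~\cite[Proposition~2.7]{Donkin}, the weight spaces of $Q_\lm$ whose weights differ from the highest one by sums of roots of $H$ form the module $Q_\zeta$ for $\SL_p$.
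As in the previous proof, a $G$-structure on the $G_1$-module $Q_\lm$ can be taken compatible with $T$. It would make this subspace an $\SL_p$-module, which is impossible.
For $\SL_n$, there are $\lfloor n/p\rfloor$ disjoint subdiagrams of type $A_{p-1}$. On each of them, $\lm$ must avoid one of the $p^{p-1}$ restricted weights.
\end{proof}

\subsection{Example}
The smallest case covered by Theorem~\ref{theorem:main} is $\SL_{13}$ in characteristic $13$. Here $m=a=2$, $b=7$,
$$
\eta=(2^3,1^6),\qquad\theta=(15^3,14^6,13^4),
$$
and the rounds of $\bi$ are $(5,5,4,\ldots,4)$, $(10,9,\ldots,9)$ and $(7,2,0,\ldots,0)$. Evaluating $\phi$ over the integers, we get
$$
\mathbf G=\begin{pmatrix}
180&99&136&76\\
99&36&76&28\\
136&76&98&56\\
76&28&56&21
\end{pmatrix},\qquad\phi\big(u(1-u)v(1-v)\big)=76-28-56+21=13.
$$
Modulo $13$, we have $\det\mathbf G\equiv4$ and $\det\mathbf G'\equiv-1$, in agreement with Lemma~\ref{lemma:det}.

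\end{document}
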